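\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title{Versal deformation rings of Artin--Schreier covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p>0$. We determine the versal deformation ring, over the Witt vectors, of an automorphism of order $p$ of $k[[t]]$, for every $p$ and every conductor $h$. Its generators are the coefficients of a monic polynomial $q$ of degree $h$, its relations are read off from $q^{p-1}$, and the versal cover is the polynomial $\int q^{p-1}dt$. The same formula applies to every group whose order is divisible by $p$ exactly once. We deduce a polynomial normal form for automorphisms of order $p$ of the $p$-adic open disc. We then show that Hurwitz trees of height one already realize all possible branching data, in both equal and mixed characteristic. Finally, we count the lifts to characteristic zero when $h<p$ and compute the multiplicities of the components of the Artin--Schreier locus.
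\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $k$ of characteristic $p>0$ and write $W$ for its ring of Witt vectors. A \emph{local action} is a finite subgroup $G\subset\Aut_k k[[t]]$. Bertin and M\'ezard \cite{BM} attached to it a \emph{versal deformation ring} $R_G$ over $W$. They showed that these rings control the deformations of all Galois covers of smooth curves. The generic fiber of $R_G$ describes the lifts of $G$ to characteristic zero. Its special fiber describes the ways in which a wild branch point can split in characteristic $p$.

The basic case is that of an Artin--Schreier cover, where $G=\langle\sigma\rangle$ has order $p$. Its only invariant is the \emph{conductor} $h=\ord_t(\sigma(t)-t)$, or equivalently the \emph{ramification jump} $m=h-1$. Bertin and M\'ezard found the Krull dimension of $R_G$ for all $h$. They computed the ring itself for $h=2$, for $p=2$, and for $(p,h)=(5,3)$; see \cite[\S\S 4--5]{BM} and \cite{BCK}. Cornelissen, Kato and M\'ezard \cite{CK,CM} extended the case $h=2$ to all weakly ramified actions. To our knowledge, no formula for $R_G$ has been available for a general conductor when $p$ is odd.

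Larger conductors have instead been studied one valuation ring at a time. Green and Matignon \cite{GM} and Henrio \cite{He} described lifts to characteristic zero by \emph{Hurwitz trees}, which are trees of projective lines carrying exact and logarithmic differential forms. Dang \cite{Da} developed the theory in equal characteristic. At the end of \cite[\S 5]{Da}, he asked whether the whole versal ring could be described by a space of differential forms.

In this paper we compute $R_G$ whenever $|G|=pe$ with $p\nmid e$. The conductor $h=m+1$ of such a group is that of its subgroup of order $p$. Let $J$ be the set of multiples of $e$ in $\{1,\dots,h\}$, with the index $1$ omitted if $p\nmid h$. Put
\[
q(t)=t^h+\sum_{i\in J}a_it^{h-i},\qquad F_j=\text{the coefficient of $t^{pj-1}$ in $q(t)^{p-1}$}.
\]
Then $F_j=0$ for $j>r:=h-\lceil h/p\rceil$. Define
\begin{equation}\label{eqR}
R_{h,e}=W[[a_i: i\in J]]\,/\,(F_1-p,\ F_2,\ \dots,\ F_r).
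\end{equation}
The relations say exactly that $q^{p-1}dt=dx_q$ for a polynomial of the form
\begin{equation}\label{eqxq}
x_q=t^p+\sum_{p\nmid n}c_nt^n,
\end{equation}
and this polynomial is unique. Our main result is the following.

\begin{theorem}\label{thmmain}
Let $G$ be a local action of order $pe$, with $p\nmid e$, and of conductor $h$. Then $R_G\cong R_{h,e}$. For a suitable parameter $t$, the versal deformation is generated by the maps $t\mapsto\zeta t$ with $\zeta^e=1$, together with the automorphisms of $R_{h,e}[[t]]$ that fix $x_q$ and are the identity modulo $q$.
\end{theorem}

In characteristic $p$ we have $dt/q=q^{p-1}dt/q^p$, and $q^p$ has derivative zero. So $R_{h,e}/p$ parameterizes the polynomials $q$ for which $dt/q$ is exact, nilpotent structure included. This answers Dang's question. The equations give the structure of the ring.

\begin{theorem}\label{thmci}
The ring $R_{h,e}$ is a complete intersection. It is flat over $W$ if $m\equiv 0$ or $-1\pmod e$, and it is killed by $p$ otherwise. The relative dimension of $R_{h,1}$ is $\lfloor h/p\rfloor$.
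\end{theorem}

In particular, we recover the solution of the local lifting problem for these groups \cite{SOS,BW,BWZ}, with no use of semistable reduction or patching.

From now on $\OO$ denotes the ring of integers of a finite extension of $W[1/p]$, which we enlarge when needed. An \emph{automorphism of the $p$-adic open disc} is an $\OO$-automorphism of $\OO[[t]]$. The versal family also accounts for those of order $p$ that reduce to the identity.

\begin{theorem}\label{thmdisc}
Let $\sigma$ be an automorphism of order $p$ of the $p$-adic open disc with $h\ge2$ geometric fixed points. Then $h\not\equiv1\pmod p$, and after a change of parameter $\sigma(t)=\lambda^{-1}\widetilde\sigma(\lambda t)$, where $0\ne\lambda\in\OO$ and $\widetilde\sigma$ belongs to the specialization of the versal deformation at an $\OO$-point of $R_{h,1}$. In particular, $\sigma$ fixes a polynomial of degree $(p-1)h+1$.
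\end{theorem}

The relations in \eqref{eqR} are homogeneous when $a_i$ has weight $i$ and $p$ has weight $(p-1)m$. This allows us to replace a whole Hurwitz tree by a single differential form. Let $\zeta_p$ be a primitive $p$-th root of unity.

\begin{theorem}\label{thmheight}
Let $h\ge 2$ with $h\not\equiv1\pmod p$.
\begin{enumerate}
\item Let $h=h_1+\dots+h_n$. The $\mathbb Z/p$-action of conductor $h$ has a deformation over $k[[s]]$ whose geometric generic fiber has conductors $h_1,\dots,h_n$ if and only if $dt/\prod_i(t-P_i)^{h_i}$ is exact for some distinct $P_1,\dots,P_n\in k$.
\item Let $n_1,\dots,n_h\in\mathbb F_p^\times$. There is an automorphism of order $p$ of the $p$-adic open disc with exactly $h$ fixed points and multipliers $\zeta_p^{n_1},\dots,\zeta_p^{n_h}$ if and only if
\[
\frac{dt}{\prod_i(t-P_i)}=\sum_{i=1}^h\frac1{n_i}\,\frac{dt}{t-P_i}
\]
for some distinct $P_1,\dots,P_h\in k$.
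\end{enumerate}
In both cases the fixed points can then be chosen equidistant.
\end{theorem}

The ``if'' statements are due to Dang \cite[\S 5.6]{Da} and to Green--Matignon and Henrio \cite{GM,He}; our contribution is the converses. Combined with \cite[Theorem 1.2]{Da}, part (1) says that a Hurwitz tree of a given type exists only if one of height one does.

For $2\le h\le p$, set
\[
\mu(h)=\frac{1}{\min(h,p-1)!}\prod_{j=1}^{m}(pj-m).
\]
Green and Matignon \cite{GM} proved that an action of small conductor has only finitely many lifts up to conjugacy. Pries and Zhu \cite{PZ} showed that the irreducible components of the moduli space of Artin--Schreier curves are the closures of the strata on which all conductors are at most $p$. We make both results quantitative.

\begin{theorem}\label{thmcount}
\leavevmode
\begin{enumerate}
\item If $h<p$, then $R_{h,1}$ is free of rank $\mu(h)$ over $W$, and the $\mathbb Z/p$-action of conductor $h$ has exactly $\mu(h)$ lifts to characteristic zero up to isomorphism.
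\item Let $g\ge2$. The moduli stack over $k$ of curves of genus $g$ with a $\mathbb Z/p$-action has multiplicity $\prod_i\mu(h_i)$ along the stratum of covers of $\mathbb P^1$ with conductors $h_1,\dots,h_n\le p$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof of Theorem \ref{thmmain} deforms the quotient map instead of the automorphism. The key point is that a deformation of an Artin--Schreier cover stays Galois exactly when its ramification divisor stays divisible by $p-1$. This holds over every base, reduced or not. It is special to degree $p$, and we do not treat groups of order divisible by $p^2$.
\end{remark}

\subsection{Structure}
Section \ref{seclocal} recalls local actions and their deformations. In \S\ref{seccriterion} we prove the divisibility criterion just mentioned. Section \ref{secversal} constructs the versal family, proves Theorem \ref{thmmain}, and gives examples. The other four theorems are proved, in order, in \S\ref{secapp}.

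\section{Local actions and their deformations}\label{seclocal}

\subsection{Local actions}
The following fact is standard. We recall the proof because we need it together with the tame part.

\begin{lemma}\label{lemunique}
Let $G$ be a local action of order $pe$, with $p\nmid e$, and with ramification jump $m$. Then $p\nmid m$ and $e\mid(p-1)m$. The pair $(m,e)$ determines $G$ up to conjugacy in $\Aut_kk[[t]]$.
\end{lemma}

\begin{proof}
By \cite[Chapter IV]{Se}, we have $G=\langle\sigma\rangle\rtimes\langle\tau\rangle$, where $\sigma$ has order $p$ and $\tau(t)\equiv\zeta t\pmod{t^2}$ for a primitive $e$-th root of unity $\zeta$. By Artin--Schreier theory, $p\nmid m$ and there is $y\in k((t))$ of order $-m$ with $\sigma(y)=y+1$.

Replace $y$ by $e^{-1}\sum_i\zeta^{im}\tau^i(y)$, which has the same leading term. Now $\tau(y)=\zeta^{-m}y$, and $\sigma(y)-y$ is still a constant. This constant is nonzero because $p\nmid m$, and we rescale $y$ to make it $1$. In the parameter $t=y^{-1/m}$ we get $\sigma(t)=t(1+t^m)^{-1/m}$ and $\tau(t)=\zeta t$. Since $\tau$ normalizes $\langle\sigma\rangle$, we have $\zeta^m\in\mathbb F_p^\times$.
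\end{proof}

\subsection{Deformations}
Let $\mathcal C$ be the category of complete Noetherian local $W$-algebras with residue field $k$. For $A\in\mathcal C$ we write $\mm$ for the maximal ideal and use a bar for reduction modulo $\mm$. A \emph{lift} of $G$ to $A$ is a subgroup of $\Aut_AA[[t]]$ that reduces isomorphically onto $G$. Two lifts are \emph{isomorphic} if they are conjugate by an automorphism that reduces to the identity. Let $D_G(A)$ be the set of isomorphism classes, which are called \emph{deformations}.

The ring $R_G$ is the hull of $D_G$ in the sense of \cite{Sch}. Thus there is a morphism $\Hom(R_G,-)\to D_G$ of functors on Artinian rings that is smooth and is bijective on tangent spaces. This determines $R_G$ up to isomorphism.

\begin{proposition}[{Local-global principle, \cite[\S 3]{BM}}]\label{proplg}
Let a finite group act faithfully on a smooth projective connected $k$-curve of genus at least $2$. Let $G_1,\dots,G_n$ be the local actions at representatives of the wildly ramified orbits. Then the universal deformation ring of the curve with its action is a power series ring over $R_{G_1}\widehat\otimes_W\cdots\widehat\otimes_WR_{G_n}$.
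\end{proposition}

A monic polynomial in $A[t]$ is \emph{distinguished} if it reduces to a power of $t$. By the Weierstrass theorems, a series with nonzero reduction is uniquely the product of a unit and a distinguished polynomial, and it is not a zero divisor.

\section{Galois covers of degree $p$ of a formal disc}\label{seccriterion}

In this section $A\in\mathcal C$ and $B=A[[t]]$. A prime denotes a derivative.

\subsection{The cover associated to an automorphism}

\begin{proposition}\label{propquotient}
Let $\sigma\in\Aut_AB$ have order $p$, and suppose that $\delta=\sigma(t)-t$ is not a zero divisor. Put $N=\prod_{i=0}^{p-1}\sigma^i(t)$. Then $B^\sigma=A[[N]]$, and $B$ is free of rank $p$ over this ring. If $x\in B^\sigma$ and $\ord_t\bar x=p$, then $B^\sigma=A[[x]]$ and
\[
x'\in\delta^{p-1}B^\times .
\]
\end{proposition}

\begin{proof}
The ideal $\delta B$ contains $\sigma(b)-b$ for all $b\in B$, so it contains $\sigma^i(t)-t$. For $0<i<p$ we can exchange the roles of $\sigma$ and $\sigma^i$. Hence all differences $\sigma^i(t)-\sigma^j(t)$ with $i\not\equiv j\pmod p$ are unit multiples of $\delta$.

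Since $\ord_t\bar N=p$, the ring $B$ is free over $A[[N]]$ with basis $1,t,\dots,t^{p-1}$. Suppose that $b=\sum b_it^i$ is invariant, with $b_i\in A[[N]]$. The polynomial $\sum b_iX^i-b$ has degree less than $p$ and vanishes at the $p$ elements $\sigma^j(t)$. Their Vandermonde determinant is not a zero divisor, so the polynomial is zero and $b=b_0$. Thus $B^\sigma=A[[N]]$.

Write $f(X)=\prod_i(X-\sigma^i(t))=\sum_if_i(N)X^i$, where $f_0(N)=(-1)^pN$. Differentiating the identity $\sum_if_i(N)t^i=0$ gives
\[
\prod_{i=1}^{p-1}(t-\sigma^i(t))+N'\sum_if_i'(N)t^i=0 .
\]
The last sum is a unit, so $N'\in\delta^{p-1}B^\times$. Any $x$ as in the statement is obtained from $N$ by an invertible substitution, which multiplies the derivative by a unit.
\end{proof}

\subsection{The automorphism associated to a cover}
Fix $h=m+1\ge2$ with $p\nmid m$, and put
\[
d=(p-1)h,\qquad x_0=t^p+\frac{t^{d+1}}{d+1}\in W[t].
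\]
Here $d+1=p+(p-1)m$ is prime to $p$ and larger than $p$. We now prove a converse of Proposition \ref{propquotient}. The substitution used in the proof is a dilatation of the diagonal, a device familiar from the ramification theory of Abbes and Saito.

\begin{proposition}\label{propgalois}
Let $x\in B$ with $\bar x=\bar x_0$. Let $q$ be a distinguished polynomial of degree $h$ such that $x'\in q^{p-1}B$. Then
\[
H=\{\sigma\in\Aut_AB:\ \sigma(x)=x,\ \ \sigma(t)\equiv t\bmod q\}
\]
is a group of order $p$. Its elements $\sigma_c$ are indexed by the roots $c\in k$ of $c^p+c=0$, and they have the form
\[
\sigma_c(t)=t+q\,\xi_c,\qquad \xi_c\equiv c\pmod{(\mm,t)}.
\]
The formation of $\sigma_c$ commutes with base change in $\mathcal C$.
\end{proposition}

\begin{proof}
The set $H$ consists of the automorphisms that fix $x$, preserve $qB$, and act trivially on $B/qB$. So it is a group. Since $h\ge2$, the map $t\mapsto t+q\xi$ is an automorphism for every $\xi\in B$. We must therefore solve the equation $x(t+q\xi)=x(t)$.

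Let $x^{[j]}$ be the $j$-th Hasse derivative, so that
\[
x(t+q\xi)-x(t)=\sum_{j\ge1}x^{[j]}q^j\xi^j .
\]
For $1\le j<p$, the series $j!\,x^{[j]}$ is the $(j-1)$-st derivative of $x'$. It is therefore divisible by $q^{p-j}$, and $j!$ is a unit. Hence
\[
x(t+q\xi)-x(t)=q^p\,\Psi(\xi),\qquad \Psi(\xi)=\sum_{j\ge1}b_j\xi^j,\qquad b_j=x^{[j]}q^{j-p}\in B .
\]
The $b_j$ tend to zero $(\mm,t)$-adically, and $b_j\in(\mm,t)$ for $j>p$. Using $\bar x=\bar x_0$ and $\bar q=t^h$, we find
\[
\bar b_j=\frac1{d+1}\binom{d+1}{j}t^{(j-1)m}\quad(1\le j<p),\qquad
\bar b_p=1+\frac1{d+1}\binom{d+1}{p}t^{(p-1)m}.
\]
It follows that
\[
\Psi(\xi)\equiv\xi+\xi^p\pmod{(\mm,t)} .
\]
This polynomial has $p$ simple roots in $k$. By Hensel's lemma in the complete local ring $B$, each root $c$ lifts to exactly one root $\xi_c$ of $\Psi$. As $q$ is not a zero divisor, these roots correspond bijectively to the elements of $H$. Compatibility with base change follows from uniqueness.
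\end{proof}

\section{The versal deformation}\label{secversal}

Fix a divisor $e$ of $(p-1)m$ and a primitive $e$-th root of unity $\zeta\in W$. Write $R=R_{h,e}$. We identify a homomorphism $R\to A$ in $\mathcal C$ with the corresponding polynomial $q\in A[t]$, and call it an \emph{$A$-point} of $R$. Let $B_n\subset A[[t]]$ be the set of series $f$ with $f(\zeta t)=\zeta^nf(t)$.

\subsection{Construction}
Let $q$ be an $A$-point of $R$. Then $x_q'=q^{p-1}$ and $\bar x_q=\bar x_0$, so Proposition \ref{propgalois} gives a group $H_q$ of order $p$. We have $q\in B_h$, and $x_q\in B_p$ because $d+1\equiv p\pmod e$. Hence $\tau\colon t\mapsto\zeta t$ normalizes $H_q$. Put
\[
G_q=H_q\rtimes\langle\tau\rangle .
\]
For $A=k$ and $q=t^h$, this is a local action of order $pe$ and conductor $h$. By Lemma \ref{lemunique} we may assume that it is $G$. Every $G_q$ is then a lift of $G$, and we obtain a morphism
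\begin{equation}\label{eqmorph}
\Hom(R,-)\longrightarrow D_G,\qquad q\longmapsto G_q .
\end{equation}

\subsection{Normal forms}
Let $U_A\subset A[t]$ be the span of the monomials $t^n$ with $n<d$ and $p\nmid n$.

\begin{definition}
A series $x\in B_p$ is \emph{normal} if $x-x_0\in\mm U_A$.
\end{definition}

Each $x_q$ is normal. Only the coefficient of $t^d$ needs checking. If $p\mid h$, then $p\mid d$ and \eqref{eqxq} applies. If $p\nmid h$, this coefficient is $(p-1)a_1/d$, which vanishes because $1\notin J$.

Since $x_0^j\equiv t^{pj}\pmod{t^d}$, we have
\begin{equation}\label{eqsplit}
k[[t]]=\bigl(t^dk[[t]]+k[[\bar x_0]]\bigr)\oplus U_k .
\end{equation}
The next lemma is the usual unfolding argument of singularity theory, applied to this decomposition.

\begin{lemma}\label{lemnormal}
Let $I\subset\mm$ be an ideal, and let $x\in B_p$ be normal modulo $I$. There are series $\gamma,\phi\in B_1$, both congruent to $t$ modulo $I$, such that $\phi\circ x\circ\gamma$ is normal.
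\end{lemma}

\begin{proof}
Let $\alpha,\beta\in B_1$ have coefficients in $I$. Since $\bar x'=t^d$, we have
\[
(t+\beta)\circ x\circ(t+\alpha)\equiv x+\alpha t^d+\beta(x_0)\pmod{\mm I}.
\]
Write $x-x_0=u+v$, where $u\in U_A$ and $v$ contains no monomial of $U_A$. Then $v\in B_p$ has coefficients in $I$. Choose $\beta$ so that $\beta(t^p)\equiv-v\pmod{t^d}$. We can take $\beta\in B_1$, because $pj\equiv p\pmod e$ implies $j\equiv1\pmod e$. Set $\alpha=-(v+\beta(x_0))/t^d$. This lies in $B_{p-d}=B_1$. The new series is normal modulo $\mm I$. We repeat the argument with $\mm I,\mm^2I,\dots$ and pass to the limit.
\end{proof}

\begin{proposition}\label{propversal}
Let $I\subset\mm$ be an ideal of $A\in\mathcal C$, and let $q_0$ be an $A/I$-point of $R$. Let $\widetilde G$ be a lift of $G$ to $A$ that reduces to $G_{q_0}$. After a change of parameter that is trivial modulo $I$, we have $\widetilde G=G_q$ for an $A$-point $q$ of $R$ lifting $q_0$.
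\end{proposition}

\begin{proof}
Let $\sigma\in\widetilde G$ have order $p$, and let $\tau\in\widetilde G$ be the lift of $t\mapsto\zeta t$. Replacing $t$ by $e^{-1}\sum_i\zeta^{-i}\tau^i(t)$, we may assume that $\tau(t)=\zeta t$.

By Proposition \ref{propquotient}, the polynomial $x_{q_0}$ is a power series in $N$ modulo $I$. It therefore lifts to a $\sigma$-invariant series $x$. The automorphism $\tau$ preserves the ring of $\sigma$-invariants, so we may replace $x$ by $e^{-1}\sum_i\zeta^{-pi}\tau^i(x)$. Now $x\in B_p$, and $x$ is normal modulo $I$. By Lemma \ref{lemnormal} we can change $t$ and $x$, trivially modulo $I$, so that $x$ is normal. The series $x$ is still $\sigma$-invariant, and still $\tau(t)=\zeta t$.

Let $q=t^h+\sum_{i=1}^ha_it^{h-i}$ be the distinguished polynomial of $\sigma(t)-t$. It lifts $q_0$. By Proposition \ref{propquotient}, $x'$ is a unit multiple of $q^{p-1}$. Since $x$ is normal, $x'$ is itself a distinguished polynomial of degree $d$. Uniqueness in Weierstrass preparation gives
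\[
x'=q^{p-1}.
\]
Comparing the coefficients of $t^{pj-1}$ gives $F_1=p$, and $F_j=0$ for $j\ge2$. If $p\nmid h$, the coefficient of $t^{d-1}$ gives $a_1=0$. As $\tau$ normalizes $\langle\sigma\rangle$, it preserves the ideal $(q)$. Hence $q(\zeta t)=\zeta^hq(t)$, and $a_i=0$ unless $e\mid i$.

Thus $q$ is an $A$-point of $R$ and $x=x_q$. Finally, $\sigma\in H_q$ by definition, so $\widetilde G=G_q$.
\end{proof}

\subsection{Proof of Theorem \ref{thmmain}}
Let $A\to A/I$ be a surjection of Artinian rings in $\mathcal C$. Suppose that a lift to $A$ is isomorphic to $G_{q_0}$ modulo $I$. Changes of parameter lift from $A/I$ to $A$, so we may assume that it equals $G_{q_0}$ modulo $I$. Proposition \ref{propversal} then shows that \eqref{eqmorph} is smooth. In particular, it is surjective on tangent spaces.

Now let $q$ be a point of $R$ over $k[\varepsilon]/(\varepsilon^2)$ such that $G_q$ is isomorphic to the constant lift. Then $x_q(t+\varepsilon\alpha)\in k[\varepsilon][[\bar x_0]]$ for some $\alpha\in k[[t]]$. Hence
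\[
x_q-\bar x_0\in\varepsilon\bigl(t^dk[[t]]+k[[\bar x_0]]\bigr).
\]
This difference also lies in $\varepsilon U_k$, so it vanishes by \eqref{eqsplit}. Therefore $q^{p-1}=t^d$, which forces $q=t^h$. The tangent map is thus injective, and $R$ is a hull of $D_G$. \qed

\medskip
With Proposition \ref{proplg} we obtain the global version.

\begin{corollary}\label{corglobal}
Let a finite group act faithfully on a smooth projective connected $k$-curve of genus at least $2$. Suppose that the wildly ramified orbits have stabilizers of orders $pe_1,\dots,pe_n$, with $p\nmid e_i$, and conductors $h_1,\dots,h_n$. Then the universal deformation ring is a power series ring over $R_{h_1,e_1}\widehat\otimes_W\cdots\widehat\otimes_WR_{h_n,e_n}$.
\end{corollary}

\subsection{Examples}
In these examples $e=1$.

\begin{example}
We first recover the known cases. If $p=2$, the relations say $a_{h-1}=2$ and $a_i=0$ for the other odd $i$. So $R$ is a power series ring in $h/2$ variables. If $p$ is odd and $h=2$, then $q=t^2+a$ and
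\[
R=W[[a]]\Big/\Bigl(\tbinom{p-1}{(p-1)/2}\,a^{(p-1)/2}-p\Bigr)\cong W[\zeta_p+\zeta_p^{-1}].
\]
If $(p,h)=(5,3)$, then $F_2=4a_3$, and $R=W[[a_2]]/(a_2^4-5)\cong W[\zeta_5]$.
\end{example}

\begin{example}
Let $(p,h)=(5,4)$ and $q=t^4+at^2+bt+c$. Then $F_3=4a$, and
\[
R=W[[b,c]]/(bc,\ b^4+4c^3-5).
\]
This ring has rank $7$ over $W$. Its two components are $W[5^{1/4}]$ and $W[5^{1/3}]$.
\end{example}

\begin{example}
Let $p=3$, and write $q=q_0(t^3)+t\,q_1(t^3)+t^2q_2(t^3)$. For every conductor, the relations of $R$ amount to the single polynomial identity $q_1^2+2q_0q_2=3$.
\end{example}

\section{Applications}\label{secapp}

\subsection{Exact differential forms and flatness}
Let $C$ be the variety of monic polynomials $q\in k[t]$ of degree $h$ such that $q(\zeta t)=\zeta^hq(t)$ and $dt/q$ is exact. Put
\[
\nu=\#\{j:\ 0\le j<h/p,\ \ j\equiv m\bmod e\}.
\]
Loci of exact forms with prescribed orders are studied by Hippold in \cite{Hi}. We need an equivariant dimension bound, which we prove directly.

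\begin{lemma}\label{lemdim}
We have $\dim C\le\nu$. If $e>1$ and $e\mid m$, then $\dim C\le\nu-1$.
\end{lemma}

\begin{proof}
Write $q=\prod_{i=1}^n(t-P_i)^{h_i}$ with distinct $P_i$. Fix the multiplicities $h_i$ and the permutation $\pi$ with $P_{\pi(i)}=\zeta P_i$; there are finitely many choices. It suffices to bound the dimension of the variety $S\subset\mathbb A^n$ of such tuples $(P_i)$ with $q\in C$.

For $g\in k[T]$, the residue $\Res_\infty\bigl(g(t^p)\,dt/q\bigr)$ is a polynomial function on $\mathbb A^n$ that vanishes on $S$. Its differential at a point of $S$ is
\[
\ell_g=\sum_ih_i\Res_\infty\Bigl(\frac{g(t^p)\,dt}{(t-P_i)\,q}\Bigr)dP_i .
\]
We claim that the forms $\ell_{T^j}$ with $h/p\le j<n$ are linearly independent.

Suppose that $\deg g<n$ and $\ell_g=0$. Let $v=\prod_{p\nmid h_i}(t-P_i)$, and divide:
\[
g(t^p)=qvu+f,\qquad \deg f<h+\deg v .
\]
The polynomials $v/(t-P_i)$ with $p\nmid h_i$ span all polynomials of degree less than $\deg v$. Hence $\Res_\infty(t^lf\,dt/qv)=0$ for $0\le l<\deg v$, and this forces $\deg f<h$. Next, $q$ divides $(qv)'$, so it divides $f'=-(qvu)'$. Therefore $f'=0$.

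It follows that $qvu$ is a polynomial in $t^p$. Its degree in $t$ is less than $pn$, and it has $n$ distinct roots, so it is zero. Thus $g(t^p)=f$ and $\deg g<h/p$. This proves the claim.

Let $\zeta$ act linearly on $\mathbb A^n$ by $(\zeta\cdot P)_{\pi(i)}=\zeta P_i$. Then $S$ lies in the fixed subspace $V$, which has dimension $\lfloor n/e\rfloor$. The function $\Res_\infty(t^{pj}dt/q)$ is homogeneous of degree $pj-m$. Since $pm\equiv m\pmod e$, it is invariant when $j\equiv m\pmod e$. As $p\nmid e$, independent invariant linear forms remain independent on $V$. We conclude that
\[
\dim S\le\lfloor n/e\rfloor-\#\{j:\ 0\le j<n,\ j\equiv m\bmod e\}+\nu .
\]
The middle term counts at least $\lfloor n/e\rfloor$ integers. If $e>1$ and $e\mid m$, then $q(0)=0$ and $n\equiv1\pmod e$, so it counts $\lfloor n/e\rfloor+1$ integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmci}]
The polynomial $F_{h-j}$ has weight $pj-m$, where $h/p\le j\le m$. It vanishes identically unless $j\equiv m\pmod e$. So $R_{h,e}$ is defined by $\lfloor m/e\rfloor+1-\nu$ relations.

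Assume first that $e>1$ or $p\mid h$. Then there are $\lfloor h/e\rfloor$ variables, and $\dim R_{h,e}/p\le\dim C$. We distinguish three cases.
\begin{itemize}
\item If $e\mid h$, the number of variables exceeds the number of relations by $\nu$, and $\dim C\le\nu$.
\item If $e>1$ and $e\mid m$, the excess is $\nu-1$, and $\dim C\le\nu-1$.
\item Otherwise the excess is $\nu-1$, and $t^2$ divides $q$.
\end{itemize}
In the first two cases, $p$ and the relations form a regular sequence in $W[[a_i:i\in J]]$. So $R_{h,e}$ is a flat complete intersection. In the third case $F_1=0$, so $p=0$ in $R_{h,e}$. Then $\dim R_{h,e}\le\nu$, and the relations again form a regular sequence.

If $e=1$ and $p\nmid h$, translation of $t$ identifies $C$ with the product of $\mathbb A^1$ and the locus $a_1=0$ in $C$. Omitting $a_1$ thus lowers both the excess and the dimension by one, and the argument of the first case applies. For $e=1$ we have $\nu=\lceil h/p\rceil$, which gives relative dimension $\lfloor h/p\rfloor$.
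\end{proof}

For the rest of the paper $e=1$ and $R=R_{h,1}$. We have just seen that $F_1,\dots,F_r$ is a homogeneous regular sequence in $k[a_i:i\in J]$. We will also use the fact that a ring in $\mathcal C$ which is flat over $W$ has an $\OO$-point for some $\OO$.

\subsection{Automorphisms of the $p$-adic open disc}

\begin{proof}[Proof of Theorem \ref{thmdisc}]
Write $\sigma(t)-t$ as the product of an element $\rho\in\OO$, a distinguished polynomial, and a unit. In characteristic zero, a nontrivial automorphism of finite order has no fixed point with multiplier $1$. So the polynomial has simple roots, and its degree is $h$. If $\rho$ is a unit, we apply Lemma \ref{lemunique} and Proposition \ref{propversal} with $I=\mm$, and take $\lambda=1$.

Assume that $\rho\in\mm$, and put $\kappa=\rho^{p-1}$ and $d=(p-1)h$. Let $x=N-N(0)$, with $N$ as in Proposition \ref{propquotient}. Then $x'/\kappa$ is integral, and its reduction has order $d>p-1$. The coefficient of $t^p$ in $x$ is a unit, so $p\in\kappa\mm$. Moreover $x=\phi(t^p)+\kappa z$, where $z\in\OO[[t]]$ and $\phi$ is invertible for composition.

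We first normalize the reduction. The series $w=\bar z'/\bar\phi'(t^p)$ has order $d$, so $w=f^{p-1}$ with $\ord_tf=h$. The form $dt/f=w\,dt/f^p$ is exact. Hence $p\nmid m$, and $dt/f=dt_1/t_1^h$ for some parameter $t_1$ of $k[[t]]$. A change of parameter $t=\gamma(t_1)$ multiplies $\bar z'$ by $\bar\gamma'$ and $\bar\phi'(t^p)$ by $(\bar\gamma')^p$. It therefore replaces $w$ by $(f/\bar\gamma')^{p-1}$, and we may assume that $w=t^d$. Now replace $x$ by $\phi^{-1}(x)$, and then by $x+\kappa\beta(x)$ for a suitable $\beta\in\OO[[t]]$. We arrive at
\[
x=t^p+\kappa z,\qquad \bar z=t^{d+1}/(d+1).
\]

Next we show that we can arrange $z-t^{d+1}/(d+1)\in U_\OO$. Suppose that this holds modulo $\mm^n$, with $n\ge1$. Let $\alpha=\sum\alpha_it^i$ and $\beta$ have coefficients in $\mm^n$, and put $\theta(t)=t+\sum\alpha_i^pt^i$. Then
\[
(t+\alpha)^p\equiv\theta(t^p)\pmod{\kappa\mm^{n+1}},\qquad \theta(t)\equiv t\pmod{\mm^{n+1}}.
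\]
It follows that
\[
(t+\kappa\beta)\circ\theta^{-1}\circ x\circ(t+\alpha)\equiv t^p+\kappa\bigl(z+\alpha t^d+\beta(t^p)\bigr)\pmod{\kappa\mm^{n+1}} .
\]
Suitable $\alpha$ and $\beta$ give the required property modulo $\mm^{n+1}$, and we pass to the limit.

Now $x'/\kappa=(p/\kappa)t^{p-1}+z'$ is a distinguished polynomial. By Proposition \ref{propquotient} it equals $q^{p-1}$, where $q$ is the distinguished polynomial of the fixed points in the new parameter. Thus $F_1(q)=p/\kappa$, $F_j(q)=0$ for $j\ge2$, and $a_1=0$ if $p\nmid h$.

Choose $\lambda$ with $\lambda^m=\rho$. By homogeneity, $\widetilde q(t)=\lambda^hq(t/\lambda)$ is an $\OO$-point of $R$, and $x_{\widetilde q}(\lambda t)=\lambda^px(t)$. For $\sigma_c\in H_{\widetilde q}$, the series
\[
\lambda^{-1}\sigma_c(\lambda t)=t+\rho\,q(t)\,\xi_c(\lambda t)
\]
define $p$ distinct automorphisms of $\OO[[t]]$ that fix $x$. The domain $\OO[[t]]$ has rank $p$ over $\OO[[x]]$, so $\sigma$ is one of them.
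\end{proof}

\subsection{Hurwitz trees of height one}

\begin{proof}[Proof of Theorem \ref{thmheight}(1)]
By Proposition \ref{propversal}, every deformation over $k[[s]]$ is of the form $G_q$. The ramification points of its geometric generic fiber are the roots of $q$. The conductor at such a point is the order of vanishing of $\sigma(t)-t$, which is the multiplicity of the root. So a deformation with conductors $h_1,\dots,h_n$ gives an exact form of the required shape over an algebraic closure of $k((s))$. By the Nullstellensatz, there is one over $k$.

Conversely, let such a form be given over $k$. If $p\nmid h$, translate so that $\sum h_iP_i=0$. By homogeneity, $q=\prod(t-sP_i)^{h_i}$ is a $k[[s]]$-point of $R$. Its roots are equidistant and have the required multiplicities.
\end{proof}

For part (2), choose $\varpi$ with $\varpi^{(p-1)m}=p$. For a monic $q^*\in k[t]$ of degree $h$, the Cartier operator fixes $dt/q^*=(q^*)^{p-1}dt/(q^*)^p$ if and only if
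\begin{equation}\label{eqlog}
F_1(q^*)=1,\qquad F_2(q^*)=\dots=F_r(q^*)=0 .
\end{equation}
So \eqref{eqlog} says that $dt/q^*$ is logarithmic. Its poles are then simple, with residues in $\mathbb F_p^\times$.

\begin{lemma}\label{lemmult}
Let $q=\prod_{i=1}^h(t-\varpi T_i)$ be an $\OO$-point of $R$ with all $T_i\in\OO$. Put $P_i=\bar T_i$ and $q^*=\prod(t-P_i)$. Then $dt/q^*$ is logarithmic. If a generator of $H_q$ has multiplier $\zeta_p^{n_i}$ at $\varpi T_i$, then $n_i\Res_{P_i}(dt/q^*)$ is nonzero and independent of $i$.
\end{lemma}

\begin{proof}
Homogeneity gives \eqref{eqlog}. The multiplier of $\sigma_c$ at $\varpi T_i$ is $1+q'(\varpi T_i)\,\xi_c(\varpi T_i)$. Hence $(\zeta_p^{n_i}-1)/\varpi^m$ reduces to $c\,(q^*)'(P_i)$. It also reduces to $n_i$ times the class of the unit $(\zeta_p-1)/\varpi^m$. The lemma follows, since the residue is $1/(q^*)'(P_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmheight}(2)]
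Suppose that the $P_i$ exist, and let $q^*=\prod(t-P_i)$. If $p\nmid h$, translate so that $\sum P_i=0$. A homogeneous regular sequence defines a flat map $(F_1,\dots,F_r)\colon\mathbb A^J_k\to\mathbb A^r_k$. So the $W$-scheme defined by \eqref{eqlog} is flat at the point $q^*$, and $q^*$ lifts to a solution $\prod(t-T_i)$ over some $\OO$. Then $q=\prod(t-\varpi T_i)$ is an $\OO$-point of $R$ with equidistant roots. By Lemma \ref{lemmult}, a suitable generator of $H_q$ has the required multipliers.

Conversely, suppose that the automorphism exists. By Theorem \ref{thmdisc}, we may assume that it comes from an $\OO$-point of $R$. This point factors through $R/\mathfrak p$ for some minimal prime $\mathfrak p$. Let $A$ be a domain, finite over $R/\mathfrak p$ and containing it, that contains $\varpi$ and the roots $t_1,\dots,t_h$ of the versal polynomial. The given point extends to $A$ after enlarging $\OO$. The multipliers at the $t_i$ are $p$-th roots of unity in $A$. At any other $\OO$-point of $A$ they therefore specialize to $\zeta_p^{bn_1},\dots,\zeta_p^{bn_h}$ for some $b\in\mathbb F_p^\times$.

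By Theorem \ref{thmci}, we have $\dim A=1+\lfloor h/p\rfloor$. Blow up the $\mm$-primary ideal $(t_1,\dots,t_h,\varpi)$ of $A$. The reduced exceptional divisor $E$ is a subvariety of $\mathbb P^h_k$ of dimension $\lfloor h/p\rfloor$. It satisfies the homogeneous equations
\[
F_1=\varpi^{(p-1)m},\qquad F_2=\dots=F_r=0,
\]
and also $a_1=0$ if $p\nmid h$. Here the $a_i$ are viewed as symmetric functions of the $t_i$. Since $F_1,\dots,F_r$ is a regular sequence, the part of $E$ on which the coordinate $\varpi$ vanishes has dimension less than $\lfloor h/p\rfloor$. So $E$ has a closed point outside this part.

The blow-up is flat over $W$, so an $\OO$-point passes through this closed point. At that $\OO$-point all $t_i/\varpi$ are integral. Lemma \ref{lemmult} now gives distinct $P_i$ such that the residues of $dt/\prod(t-P_i)$ are proportional to the $1/n_i$. Multiplying all $P_i$ by $u\in k^\times$ multiplies these residues by $u^{-m}$, so we can make them equal to $1/n_i$.
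\end{proof}

\subsection{Counting lifts and multiplicities}
By a lift to characteristic zero we mean a lift to some $\OO$ inside a fixed algebraic closure of $W[1/p]$. Two lifts are identified if they become isomorphic over a larger $\OO$.

\begin{proof}[Proof of Theorem \ref{thmcount}]
The length of a graded Artinian complete intersection is the product of the weights of the relations divided by the product of the weights of the variables. For $h\le p$, the relations of $R/p$ have weights $pj-m$ with $1\le j\le m$.

(1) Let $h<p$. The variables have weights $2,\dots,h$. By Theorem \ref{thmci}, $R/p$ is Artinian and $R$ is flat. Hence $R$ is free of rank $\mu(h)$ over $W$.

To see that $R[1/p]$ is reduced, choose an Artin--Schreier cover of $\mathbb P^1$ of genus at least $2$ whose conductors all equal $h$. By Corollary \ref{corglobal}, its universal deformation ring is a power series ring over a tensor power of $R$, and so contains $R$. This ring is a completed local ring of the stack of curves with a $\mathbb Z/p$-action. That stack is of finite type over $W$ and is smooth in characteristic zero. By excellence, the ring becomes regular after inverting $p$. Thus $R[1/p]$ is reduced and has exactly $\mu(h)$ geometric points.

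By Proposition \ref{propversal}, every lift comes from one of these points. Suppose that $f_1,f_2\colon R\to\OO$ give isomorphic lifts. Consider the surjection $\OO[[s]]\to\OO\times_k\OO$ given by evaluation at $0$ and at a uniformizer. The lift over $\OO\times_k\OO$ defined by $(f_1,f_2)$ is isomorphic to the one defined by $(f_1,f_1)$, so it extends to $\OO[[s]]$. By Proposition \ref{propversal}, the pair $(f_1,f_2)$ lifts to a homomorphism $R\to\OO[[s]]$. As $R$ is finite over $W$, its image lies in $\OO$. Hence $f_1=f_2$.

(2) Consider first the local ring for $h=p$. The variety $C$ is stable under affine changes of $t$, and $\dim C\le1$ by Lemma \ref{lemdim}. A polynomial with two distinct roots has a two-dimensional orbit, so $C=\{t^p+a_p\}$. The Cohen--Macaulay ring $R/p$ is therefore finite and free over $k[[a_p]]$, which is also its reduced quotient. Its rank is the length of $R/(p,a_p)$. The remaining variables have weights $1,\dots,p-1$, so this length is $\mu(p)$.

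Now apply Corollary \ref{corglobal} at a point of the given stratum. The completed local ring of the stack over $k$ is free of rank $\prod\mu(h_i)$ over a power series ring, and this power series ring maps isomorphically onto its reduced quotient. Its length at the unique minimal prime is therefore $\prod\mu(h_i)$.
\end{proof}

\begin{example}
For $p=5$ we have $\mu(2)=2$, $\mu(3)=4$, $\mu(4)=7$ and $\mu(5)=44$. In genus $14$, the Artin--Schreier locus has five components. They are indexed by $\{5,4\}$, $\{5,2,2\}$, $\{4,3,2\}$, $\{3,3,3\}$ and $\{3,2,2,2\}$, and their multiplicities are $308$, $176$, $56$, $64$ and $32$.
\end{example}

\end{document}
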